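# The sharp Payne–Pólya–Weinberger inequality for the Robin Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$ and for every positive Robin parameter, the ball uniquely maximizes the second Robin eigenvalue among bounded Lipschitz domains with a given first eigenvalue. This extends the Ashbaugh–Benguria theorem to Robin boundary conditions and determines the exact range of the first two Robin eigenvalues.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain, and let $b\in L^\infty(\partial\Omega)$ be positive. Write $\lambda_1(\Omega,b)<\lambda_2(\Omega,b)\le\cdots$ for the eigenvalues of

$$-\Delta u=\lambda u\ \text{ in }\Omega,\qquad \partial_\nu u+bu=0\ \text{ on }\partial\Omega .$$

The main case is that of a constant $b\equiv\beta>0$.

For Dirichlet conditions, Payne, Pólya and Weinberger [PPW] conjectured that the ball maximizes $\lambda_2/\lambda_1$, and Ashbaugh and Benguria [AB1] proved it. Payne and Schaefer [PS] asked in 2001 for which Robin parameters the ball remains optimal. Henrot [H, Open problem 15] restated the question.

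The Robin ratio is not scale invariant, so the comparison ball must be specified. The ball of equal volume does not work. Bucur gave a counterexample (see [L]), and Dai and Sun [DS, Theorem 1.4] showed that for every $\beta>0$ the ratio is unbounded among smooth connected domains of given volume.

The other natural choice is the ball with the same first eigenvalue. This is the form that the Dirichlet theorem takes on the hemisphere [AB2] and in hyperbolic space [BL], where scale invariance is also lost. We prove that this form holds for all $\beta>0$.

### Best previous results

- Payne and Schaefer [PS] proved the non-sharp bound $\lambda_2/\lambda_1\le1+4/n$ when $\beta>\lambda_1\max_{\partial\Omega}x\cdot\nu$.
- Dai and Shi [DSh] applied the Ashbaugh–Benguria method to those level sets of the first eigenfunction $u$ that do not meet $\partial\Omega$. Their bound depends on the volume radius $\widetilde R$ of $\{u>\max_{\partial\Omega}u\}$.
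- Dai and Sun [DS, Theorem 1.2] sharpened this for $C^2$ domains. They bound $\lambda_2/\lambda_1$ by the ratio of the ball of radius $\widetilde R$, with its Robin parameter adjusted to match $\lambda_1$. If no such parameter exists, the bound is the Dirichlet ratio of the ball.

The last two bounds require knowledge of the eigenfunction.

### New results

The map $R\mapsto\lambda_1(B_R,\beta)$ is a decreasing bijection of $(0,\infty)$, so the radius below is well defined.

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$, $n\ge 2$, be a bounded Lipschitz domain. Let $\beta>0$, and let $b\in L^\infty(\partial\Omega)$ satisfy $b\ge\beta$. Define $R$ by $\lambda_1(B_R,\beta)=\lambda_1(\Omega,b)$. Then*

$$\lambda_2(\Omega,b)\le\lambda_2(B_R,\beta).$$

*Equality holds if and only if $\Omega$ is a ball of radius $R$ and $b=\beta$ almost everywhere.*

In particular, when $\beta$ is known, the first two eigenvalues decide whether a domain is a ball.

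**Corollary 2.** *Fix $\beta>0$ and take all eigenvalues with parameter $\beta$.*

1. *Each ball $B$ uniquely maximizes $\lambda_2/\lambda_1$, up to translation, among bounded Lipschitz domains with $\lambda_1(\Omega)\le\lambda_1(B)$.*
2. *The ball uniquely maximizes $\lambda_2/\lambda_1$ among bounded convex domains of given inradius.*
3. *Define $\Lambda$ by $\Lambda(\lambda_1(B_R))=\lambda_2(B_R)$. The range of $(\lambda_1,\lambda_2)$ over bounded Lipschitz open sets, connected or not, is exactly $\{(x,y):0<x\le y\le\Lambda(x)\}$.*

Theorem 1 is thus the best possible bound on $\lambda_2$ in terms of $\lambda_1$ and $\beta$. The bound of [DS] implies it only when $\widetilde R\ge R$. That condition holds on a fixed smooth domain once $\beta$ is large enough, but it fails in general. For the rectangle $(-2,2)\times(-1,1)$, for example, $\widetilde R\to2^{1/4}$ and $R\to4/3$ as $\beta\to0$. Laugesen's fixed-volume conjecture for convex domains [L, Conjecture G] is a different statement, and we do not decide it.

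### Method

The difficulty lies in the level sets that meet $\partial\Omega$. We handle them with the idea of Alvino, Chiacchio, Nitsch and Trombetti [ACNT], which originates in [ANT] and was developed for the Poisson equation. One applies the isoperimetric inequality to the whole boundary of each level set, expresses the flux through the part on $\partial\Omega$ by the Robin condition, and integrates that part over the levels by Fubini's theorem.

We keep the boundary part exactly, instead of estimating it. It then cancels in a new differential inequality, (15) below, for a quadratic expression in the flux. An explicit multiplier turns (15) into the weighted estimate required by the trial functions of [AB1]. This replaces Chiti's comparison theorem, on which the Dirichlet proof rests.

## 2. The ball

Rescale so that $R=1$, and put

$$m=n-1,\qquad \lambda=\lambda_1(B_1,\beta),\qquad \Gamma=\lambda_2(B_1,\beta)-\lambda .$$

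Let $v(r)$ be the regular radial solution of $-\Delta v=\lambda v$ with $v(0)=1$, and let $\ell_1<\ell_2<\cdots$ be its positive zeros. The product formula for Bessel functions gives

$$\phi(r):=-\frac{v'(r)}{v(r)}=\sum_k\frac{2r}{\ell_k^2-r^2}\qquad(0\le r<\ell_1).$$

Here $\ell_1>1$ and $\phi(1)=\beta$. Set

$$\theta=r\phi'/\phi,\qquad \delta=\beta-\phi .$$

The function $\phi$ is an odd power series with positive coefficients. Hence $\phi$ is increasing and convex, $\theta>1$, and $r\phi(\theta-1)=r^2\phi'-r\phi$ is strictly increasing. The equation for $v$ gives

$$\phi'=\lambda+\phi^2-\frac{m\phi}{r},\qquad \frac{r\phi''}{\phi'}=2r\phi-m+\frac m\theta. \tag{1}$$

The second eigenspace of the ball is spanned by the functions $v_2(r)x_i/r$, where $v_2$ is odd and analytic, $v_2'(0)>0$, and $v_2>0$ on $(0,1]$; see [FL, Section 5]. Put $g=v_2/v$, normalized by $g(1)=1$. Then

$$g''+\Big(\frac mr-2\phi\Big)g'+\Big(\Gamma-\frac m{r^2}\Big)g=0,\qquad g'(1)=0. \tag{2}$$

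Extend $g$ by $1$ for $r\ge1$, and define

$$W=\Gamma g^2-g'^2-\frac{mg^2}{r^2}.$$

By (2),

$$W=-(gg')'-\Big(\frac mr-2\phi\Big)gg'\quad\text{on }(0,1]. \tag{3}$$

Equivalently $r^mv^2W=-(r^mv^2gg')'$, so $\int_{B_1}Wv^2\,dx=0$.

Finally let $z=rg'/g$. Then $z(0)=1$, $z(1)=0$, and on $(0,1]$

$$rz'=(1-z)(z+m)+2r\phi z-\Gamma r^2. \tag{4}$$

Applying $r\frac d{dr}-2$ to (4) eliminates $\Gamma$:

$$r^2z''=(2-m-2z+2r\phi)\,rz'-2(1-z)(z+m)+2r\phi(\theta-1)z. \tag{5}$$

The next lemma is the Robin version of a lemma of Ashbaugh and Benguria. It is known [DSh, DS], and we include a short proof.

**Lemma 3.** *We have $\Gamma>m$. On $(0,1)$ we have $0<z<1$ and $z'\le0$. The function $W$ is continuous and strictly increasing on $(0,\infty)$, and positive on $[1,\infty)$.*

*Proof.* The function $r^mv^2g'$ vanishes at $0$ and $1$, and its derivative is $r^mv^2g\,(m/r^2-\Gamma)$. This derivative must change sign, and it does so once, from positive to negative. Hence $\Gamma>m$, and $z>0$ on $(0,1)$.

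At a critical point of $z$ in $(0,1)$, equation (5) reads $r^2z''=2z\,[h(r)-k(z)]$, where

$$h(r)=r\phi(\theta-1),\qquad k(z)=\frac{(1-z)(z+m)}z .$$

The function $h$ is positive and strictly increasing, and $k$ is strictly decreasing on $(0,\infty)$.

If $z\ge1$ somewhere in $(0,1)$, then $z$ has an interior maximum at which $k(z)\le0$. There $z''>0$, which is impossible. So $z<1$.

If $z$ is not nonincreasing, it has an interior local minimum $r_1$ and an interior local maximum $r_2>r_1$ with $z(r_1)<z(r_2)$. Then $h(r_1)\ge k(z(r_1))>k(z(r_2))\ge h(r_2)$, a contradiction.

Now write $W=\Gamma g^2-(z^2+m)(g/r)^2$. On $(0,\infty)$, $g$ is nondecreasing, $z\ge0$ is nonincreasing, and $g/r$ is strictly decreasing. So $W$ is strictly increasing, and $W(1)=\Gamma-m>0$. ∎

We also need upper bounds on the rate at which $z$ decreases.

**Lemma 4.** *We have*

$$\Gamma-m\le\frac{2n}{m}\,\theta(1), \tag{6}$$

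$$-\frac{z'}z\le\frac{\phi'}\delta+\delta\quad\text{on }(0,1). \tag{7}$$

*Proof.* Put

$$D=-\frac{z'}{\phi'}\ge0,\qquad X=1-z-\frac m{2n}\phi D .$$

Then $-rz'=\theta\phi D$ and $r\phi D'=-r^2z''/\theta-\phi D\,r\phi''/\phi'$. By (1) and (5),

$$r\phi D'=\Big(2(1-z)-\frac m\theta\Big)\phi D+\frac{2(1-z)(z+m)}\theta-2r\phi z\Big(1-\frac1\theta\Big).$$

Substitute $1-z=X+\frac m{2n}\phi D$ in the middle term. Since $n=m+1$, this gives

$$r\phi D'=(1-z)\Big(2-\frac m{n\theta}\Big)\phi D+\frac{2(z+m)}\theta X-2r\phi z\Big(1-\frac1\theta\Big). \tag{8}$$

At any point where $X<0$, equation (8) yields

$$\frac{2n}m\,rX'=\frac{n+1}m\,\theta\phi D-r\phi D'>\Big(\frac{n+1}m\theta+\frac m{n\theta}-2\Big)\phi D\ge0 .$$

The last step is the arithmetic–geometric mean inequality. Since $X(0)=0$, it follows that $X\ge0$ on $[0,1]$.

By (4), $\Gamma-m=-z'(1)=\theta(1)\phi(1)D(1)$. So $X(1)\ge0$ is exactly (6).

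Since $X\ge0$, equation (8) also gives $D'\ge-2z$. Let $r\le s\le1$. As $z$ is nonincreasing and $\phi$ is convex,

$$D(s)\ge D(r)-2z(r)(s-r)\ge D(r)-2z(r)\,\frac{\phi(s)-\phi(r)}{\phi'(r)} .$$

Therefore

$$z(r)=\int_r^1D(s)\phi'(s)\,ds\ \ge\ D(r)\delta(r)-\frac{z(r)\delta(r)^2}{\phi'(r)} .$$

Multiplying by $\phi'/(z\delta)$ gives (7). ∎

## 3. The multiplier

For $r\ge1$ let $Q(r)=\theta(1)+m(1-1/r)$. Then $Q\ge1$, and (1) gives $\beta Q=\lambda+\beta^2-m\beta/r$. Define

$$K=\begin{cases}\dfrac{gg'}{\phi\,\delta},&0<r<1,\\[2ex] \dfrac{W}{\beta^2Q},&r\ge1,\end{cases}\qquad\qquad \Phi=\begin{cases}\phi,&0<r<1,\\ \beta,&r\ge1.\end{cases}$$

The first expression for $K$ has removable singularities at $0$ and $1$. By (3), its limit at $1$ is $W(1)/(\beta\phi'(1))=W(1)/(\beta^2Q(1))$. Hence $K$ is positive, Lipschitz on bounded subsets of $[0,\infty)$, and smooth except possibly at $r=1$.

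**Lemma 5.** *For $r>0$, $r\neq1$, and $0\le y\le\Phi(r)$,*

$$E(r,y):=W+K'\,y(\beta-y)+K\Big[\lambda(\beta-2y)+\Big(\frac mr-\beta\Big)y^2\Big]\ \ge\ 0 .$$

*Proof.* We first check that $E(r,\Phi(r))=0$. For $r>1$, this is $E(r,\beta)=W-\beta^2KQ=0$. For $r<1$, insert $gg'=K\phi\delta$ into (3) and use (1):

$$W+K'\phi\delta=-K\Big[(\beta-2\phi)\phi'+\Big(\frac mr-2\phi\Big)\phi\delta\Big]=-K\Big[\lambda(\beta-2\phi)+\Big(\frac mr-\beta\Big)\phi^2\Big].$$

Consequently $E(r,y)=(\Phi-y)L(y)$, where

$$L(y)=K'(\Phi+y-\beta)+K\Big[2\lambda+\Big(\beta-\frac mr\Big)(\Phi+y)\Big].$$

Since $L$ is affine, it suffices to show that $L(0)\ge0$ and $L(\Phi)\ge0$.

*Case $r<1$.* From $K=g^2z/(r\phi\delta)$ we get

$$\frac{K'}K=\frac{2z-1}r+\frac{z'}z-\frac{\phi'}\phi+\frac{\phi'}\delta .$$

We have $|2z-1|/r\le1/r\le\phi'/\phi$. Together with $z'\le0$ and (7), this gives

$$-\frac{2\phi'}\phi-\delta\ \le\ \frac{K'}K\ \le\ \frac{\phi'}\delta . \tag{9}$$

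By (1), $\lambda+(\beta-m/r)\phi=\phi'+\phi\delta$. Hence

$$\frac{L(0)}K=-\delta\frac{K'}K+\lambda+\phi'+\phi\delta,\qquad \frac{L(\phi)}K=(\phi-\delta)\frac{K'}K+2\phi'+2\phi\delta .$$

The upper bound in (9) gives $L(0)>0$. If $\phi\le\delta$, the same bound gives $(\phi-\delta)K'/K\ge-\phi'$. If $\phi\ge\delta$, the lower bound gives $(\phi-\delta)K'/K\ge-2\phi'-\phi\delta$. In both cases $L(\phi)>0$.

*Case $r>1$.* Here $\beta L(0)=E(r,0)=W+\lambda\beta K>0$, and $L(\beta)=\beta(K'+2KQ)$. By (6),

$$W=\Gamma-\frac m{r^2}\le\frac{2n}m\theta(1)+2m\Big(1-\frac1r\Big)\le\frac{2n}mQ .$$

Therefore

$$\frac{K'}K=\frac{2m}{r^3W}-\frac m{r^2Q}\ \ge\ -\frac1{r^2Q}\Big[m\Big(1-\frac1r\Big)+\frac m{nr}\Big]\ \ge\ -1,$$

because the bracket is at most $Q$. Since $Q\ge1$, we get $L(\beta)>0$. ∎

## 4. Level sets of the first eigenfunction

Let $u>0$ be a first eigenfunction of $(\Omega,b)$, with eigenvalue $\lambda$. It is bounded and smooth in $\Omega$. On $\partial\Omega$, $u$ denotes the trace. Put $M=\sup u$.

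For $0<t<M$, let $U_t=\{x\in\Omega:u>t\}$, and define $r(t)>0$ by $|U_t|=\omega_nr(t)^n$, where $\omega_n=|B_1|$. Set

$$P(t)=n\omega_nr(t)^{m},\qquad a(t)=\int_{\Omega\cap\{u=t\}}\frac{d\mathcal H^{n-1}}{|\nabla u|},\qquad S(t)=\int_{\partial\Omega\cap\{u>t\}}b\,d\mathcal H^{n-1}.$$

Since $\Delta u<0$, the set $\{\nabla u=0\}$ has measure zero. The coarea formula then gives $|U_t|=\int_t^Ma(s)\,ds$. So $r$ is locally absolutely continuous on $(0,M)$, and $r(t)\to0$ as $t\to M$.

Define the reduced flux

$$F(t)=\lambda\int_{U_t}u\,dx-\int_{\partial\Omega}b\,(u-t)_+\,d\mathcal H^{n-1}=\int_t^M\big(\lambda s\,a(s)-S(s)\big)\,ds .$$

The second equality follows from the coarea formula and Fubini's theorem.

**Throughout this section a dot denotes $-d/dt$.** Almost everywhere,

$$\dot r=\frac aP,\qquad \dot P=\frac{ma}r,\qquad \dot F=\lambda ta-S. \tag{10}$$

The next lemma is our version of [ACNT, Lemma 3.1].

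**Lemma 6.** *We have $F\ge0$. For almost every $t\in(0,M)$ and all $c\ge0$,*

$$2c\Big(P-\frac S\beta\Big)\le F-tS+c^2a. \tag{11}$$

*Proof.* Let $T_\varepsilon=\varepsilon^{-1}\min\{(u-t)_+,\varepsilon\}$. Test the equation with $T_\varepsilon$ and let $\varepsilon\to0$. For almost every $t$,

$$\int_{\Omega\cap\{u=t\}}|\nabla u|\,d\mathcal H^{n-1}=\lambda\int_{U_t}u\,dx-\int_{\partial\Omega\cap\{u>t\}}bu\,d\mathcal H^{n-1}=F-tS. \tag{12}$$

As $F$ is continuous, $F\ge0$ everywhere.

Next apply the isoperimetric inequality, in its $BV$ Sobolev form, to the extension of $T_\varepsilon$ by zero:

$$n\omega_n^{1/n}\|T_\varepsilon\|_{L^{n/(n-1)}(\Omega)}\le\int_\Omega|\nabla T_\varepsilon|\,dx+\int_{\partial\Omega}T_\varepsilon\,d\mathcal H^{n-1}.$$

Let $\varepsilon\to0$ and use $b\ge\beta$. For almost every $t$,

$$P\le\mathcal H^{n-1}(\Omega\cap\{u=t\})+S/\beta. \tag{13}$$

Finally, integrate $2c\le|\nabla u|+c^2/|\nabla u|$ over $\Omega\cap\{u=t\}$ and use (12) and (13). ∎

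Put $q=F/P\ge0$. The following estimate is a form of the argument by which Bossel [B] and Daners [D] proved the Robin Faber–Krahn inequality.

**Lemma 7.** *If $r(t)\le1$, then $q(t)\le t\,\phi(r(t))$.*

*Proof.* The set $\{t:r(t)\le1\}$ is an interval with right endpoint $M$. On it, let $H=t^2P\phi(r)-tF$. By (1) and (10), $-\frac{d}{dt}\big(P\phi(r)\big)=(\lambda+\phi^2)a$. Using (11) with $c=t\phi$, we obtain

$$\dot H=-2t\phi P+t^2\phi^2a+F+tS\ \ge\ 2tS\Big(1-\frac\phi\beta\Big)\ \ge\ 0 .$$

Thus $H$ is nonincreasing in $t$. It tends to $0$ as $t\to M$, so $H\ge0$. ∎

**Proposition 8.** *We have*

$$\int_0^MW(r(t))\,t^2a(t)\,dt\ \ge\ 0. \tag{14}$$

*Proof.* Consider

$$N=\beta tF-\frac{F^2}P=Pq\,(\beta t-q).$$

By (10) and the identity $qP=F$,

$$\begin{aligned}\dot N&=-\beta F+(\beta t-2q)(\lambda ta-S)+\frac mrq^2a\\ &=a\Big[\lambda t(\beta t-2q)+\frac mrq^2\Big]+\beta\Big[F-tS-2q\Big(P-\frac S\beta\Big)\Big].\end{aligned}$$

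By (11) with $c=q$, the last bracket is at least $-q^2a$. Hence

$$\dot N\ \ge\ a\Big[\lambda t(\beta t-2q)+\Big(\frac mr-\beta\Big)q^2\Big]. \tag{15}$$

The boundary term $S$ no longer appears.

Let $Z(t)=K(r(t))\max\{N(t),0\}$. This function is locally absolutely continuous on $(0,M)$. We claim that

$$\dot Z+W(r)\,t^2a\ge0\quad\text{almost everywhere.} \tag{16}$$

There are three sets to consider.

- *The set where $r(t)=1$.* Almost everywhere on it, $a=0$ and $K(r(t))$ has derivative zero. Then (15) gives $\dot N\ge0$, so $\dot Z\ge0$.

- *The set where $r(t)\ne1$ and $N<0$.* Here $q>\beta t$, so $r>1$ by Lemma 7. Thus $W(r)>0$, while $\dot Z=0$.

- *The set where $r(t)\ne1$ and $N\ge0$.* Here $q\le\beta t$. Together with Lemma 7, this gives $0\le q/t\le\Phi(r)$. Almost everywhere on this set, $\max\{N,0\}$ and $N$ have the same derivative. By (10), (15) and Lemma 5,
$$\dot Z+Wt^2a=K'aq(\beta t-q)+K\dot N+Wt^2a\ \ge\ t^2a\,E(r,q/t)\ \ge\ 0 .$$

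This proves (16).

We have $0\le Z\le\beta tF\,K(r)$, and both $F$ and $K(r(t))$ are bounded. So $Z\to0$ as $t\to0$. Also $Z\to0$ as $t\to M$, because $F\to0$ there. Integrating (16) over $(0,M)$ gives (14). ∎

## 5. Proof of Theorem 1

We use the trial functions of Weinberger [W] and Ashbaugh–Benguria [AB1].

Let $G(r)=\int_0^rg$. The function $x_0\mapsto\int_\Omega G(|x-x_0|)u^2dx$ is $C^1$ and coercive. Place the origin at a minimum point. Then the Lipschitz functions $f_i=g(|x|)x_i/|x|$ satisfy $\int_\Omega f_iu^2=0$, so each $f_iu$ is orthogonal to $u$.

Testing the equation for $u$ with $f_i^2u$ gives

$$\int_\Omega|\nabla(f_iu)|^2+\int_{\partial\Omega}b\,(f_iu)^2-\lambda\int_\Omega(f_iu)^2=\int_\Omega|\nabla f_i|^2u^2 .$$

By the variational principle, the left side is at least $(\lambda_2(\Omega,b)-\lambda)\int_\Omega f_i^2u^2$. Sum over $i$, using $\sum f_i^2=g^2$ and $\sum|\nabla f_i|^2=g'^2+mg^2/|x|^2$. This gives

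$$\big(\lambda_2(B_1,\beta)-\lambda_2(\Omega,b)\big)\int_\Omega g(|x|)^2u^2\,dx\ \ge\ \int_\Omega W(|x|)\,u^2\,dx. \tag{17}$$

Since $W$ is strictly increasing, the centered ball minimizes $\int_UW(|x|)\,dx$ among sets $U$ of given volume, uniquely up to null sets. Also $\int_{B_{r(t)}}W\,dx=\int_t^MW(r(s))a(s)\,ds$. By Fubini's theorem and Proposition 8,

$$\begin{aligned}\int_\Omega Wu^2\,dx&=\int_0^M2t\int_{U_t}W\,dx\,dt\\ &\ge\int_0^M2t\int_{B_{r(t)}}W\,dx\,dt=\int_0^MW(r(t))\,t^2a(t)\,dt\ \ge\ 0.\end{aligned} \tag{18}$$

Together, (17) and (18) prove the inequality.

Suppose now that equality holds. Then both inequalities in (18) are equalities. So for almost every $t$, the set $U_t$ agrees with $B_{r(t)}$ up to a null set. Letting $t\to0$ shows that the Lipschitz domain $\Omega$ is a ball $B_{r_0}$. Moreover $u$ is radial, and hence a multiple of $v$.

Positivity of $u$ and the boundary condition give $r_0<\ell_1$ and $b=\phi(r_0)$ almost everywhere. Since $b\ge\beta=\phi(1)$, we have $r_0\ge1$. Finally,

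$$0=\int_{B_{r_0}}Wv^2\,dx=\int_{B_{r_0}\setminus B_1}Wv^2\,dx,$$

and $W>0$ on $[1,\infty)$. Hence $r_0=1$ and $b=\beta$. The converse is immediate. ∎

## 6. Proof of Corollary 2

**(1)** Let $\rho(\tau)=\lambda_2(B_1,\tau)/\lambda_1(B_1,\tau)$. By [DS, Theorem 1.3], $\rho$ is strictly decreasing on $(0,\infty)$. If $\lambda_1(\Omega)\le\lambda_1(B_s)$, then $R\ge s$. Theorem 1 and scaling give

$$\frac{\lambda_2(\Omega)}{\lambda_1(\Omega)}\le\rho(\beta R)\le\rho(\beta s)=\frac{\lambda_2(B_s)}{\lambda_1(B_s)} .$$

Equality throughout forces $\Omega$ to be a ball of radius $R=s$.

**(2)** Let $\Omega\supset B_s$ be convex. By (1), it suffices to show that $\lambda_1(\Omega)\le\lambda_1(B_s)$. We use the classical method of similar level sets, due to Pólya and Szegő.

Let $p$ be the Minkowski gauge of $\Omega$. Then

$$|\nabla p|\le\frac1s,\qquad |\{p<t\}|=t^n|\Omega|,\qquad s\,|\partial\Omega|\le\int_{\partial\Omega}x\cdot\nu=n|\Omega| .$$

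Let $w(|x|)$ be the first eigenfunction of $B_s$, and put $\psi=w(sp)$ and $\kappa=|\Omega|/|B_s|$. The three facts above give

$$\int_\Omega\psi^2=\kappa\int_{B_s}w^2,\qquad \int_\Omega|\nabla\psi|^2\le\kappa\int_{B_s}|\nabla w|^2,\qquad \int_{\partial\Omega}\psi^2\le\kappa\int_{\partial B_s}w^2 .$$

The Rayleigh principle now yields $\lambda_1(\Omega)\le\lambda_1(B_s)$.

**(3)** Apply Theorem 1 to a component that carries the first eigenvalue. This gives $\lambda_2\le\Lambda(\lambda_1)$. Conversely, let $0<x\le y\le\Lambda(x)$. The union of two separated balls with first eigenvalues $x$ and $y$ has $\lambda_1=x$ and $\lambda_2=\min\{y,\Lambda(x)\}=y$. ∎
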